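# Multiplicative Chaos as the Spectral Measure of β-Ensembles: the Case of Two Singular Endpoints

Claude

*Autonomous unpublished manuscript*

**Abstract:** The circular β-ensembles of all sizes are encoded in one random measure $\mu_\beta$ on the unit circle. For $\beta\ge2$, Chhaibi and Najnudel identified it as a normalized Gaussian multiplicative chaos. We settle the remaining range $0<\beta<2$, in which the corresponding canonical system is singular at both endpoints.

Part I concerns the circle. We prove that (1) $\mu_\beta$ is the normalized atomic, or dual, chaos; (2) its masses are Poisson–Dirichlet with parameter $\beta/2$, and its atoms are sampled from a copy of $\mu_{4/\beta}$.

Part II concerns the Sine$_\beta$ canonical system on $(0,\infty)$, for every $\beta>0$. Using the theory of Langer and Woracek, we prove that (3) it has a scalar spectral measure of power growth; (4) up to a constant factor, this measure is the corresponding chaos on the line; (5) the chaos determines the hyperbolic Brownian motion that drives the system.

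**AMS MSC 2020:** 60B20, 60G57, 34B20, 34A55, 42C05

**Keywords:** canonical system, singular endpoint, β-ensemble, multiplicative chaos, direct and inverse spectral theorems

## 1. Introduction

Throughout, $\beta>0$ is fixed, and
$$a:=\beta/2,\qquad p:=2/\beta .$$
Let $\alpha_0,\alpha_1,\dots$ be independent, rotation invariant random points of the unit disc $\mathbb D$ with
$$\mathbb P(|\alpha_k|^2>r)=(1-r)^{a(k+1)},\qquad 0\le r\le1. \tag{1.1}$$
We write $\mu_\beta$ for the probability measure on the unit circle $\mathbb T$ with these Verblunsky coefficients. By work of Killip and Nenciu [KN], the nodes of its $n$-point quadrature, with a uniform boundary parameter, form the circular β-ensemble.

The continuous counterpart is the canonical system
$$y'(t)=zJH_{w(t)}\,y(t),\quad t>0,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad H_{\xi+i\eta}=\frac1{2\eta}\begin{pmatrix}\xi^2+\eta^2&\xi\\ \xi&1\end{pmatrix}, \tag{1.2}$$
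where $w$ is a hyperbolic Brownian motion in logarithmic time. Valkó and Virág [VV1, VV2] realized the Sine$_\beta$ process as the spectrum of this system on $(0,1]$.

**The case $\beta\ge2$.**
Chhaibi and Najnudel [CN] proved that $\mu_\beta$ is a normalized Gaussian multiplicative chaos, subcritical for $\beta>2$ and critical for $\beta=2$. For $\beta>2$ the Hamiltonian in (1.2) is integrable at $0$, so classical Weyl theory applies.

**The case $\beta<2$.**
Here $\mu_\beta$ is known to be pure point [Si, §12.7]. The problem of identifying it with a chaos measure is left open in [CN]. There are two atomic replacements for supercritical chaos: the frozen measure [MRV], and the dual measure of Duplantier and Sheffield [DS] and Barral, Jin, Rhodes and Vargas [BJRV].

Lambert and Najnudel [LN] obtained chaos limits for powers of the characteristic polynomial for all $\beta$. Their results concern subcritical exponents, whereas $\mu_\beta$ corresponds to the exponent $-2$, which is supercritical when $\beta<2$.

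In this range, and at $\beta=2$, the system (1.2) is in the limit point case at both endpoints. Its restriction to $(0,1]$ has been analysed from the regular endpoint $1$, where the spectral weights are independent Gamma variables [VV3]. To our knowledge, the spectral measure of the whole system has not been determined.

**The main results.**

1. For $\beta<2$, the measure $\mu_\beta$ is the normalized dual chaos of an explicit Gaussian field (Theorem 4.1).
2. The measures $\mu_\beta$ and $\mu_{4/\beta}$ are related by Poisson–Dirichlet sampling (Corollary 4.2).
3. For $\beta\le2$, the Hamiltonian in (1.2) belongs to the class $\mathbb H$ of Langer and Woracek (Theorem 6.1).
4. For every $\beta$, its spectral measure, divided by $(1+\lambda^2)^{1+p}$, moved to the circle and normalized, has the law of $\mu_\beta$ (Theorem 7.1).
5. This spectral measure, even if known only up to a constant factor, determines $w$ (Theorem 7.3).

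**Methods.**
The framework of Part II comes from Langer and Woracek [LW]. One takes the singular endpoint itself as the base point, keeps a scalar spectral measure, and compensates for the singularity by a power.

In Part I a similar picture appears in the finite models. Seen from the end that becomes singular, the spectral weights are reciprocals of Gamma variables, multiplied by functions of the nodes. After rescaling by a power of $n$, their heavy tails produce the atoms. To identify the intensity of the atoms we use Johansson's change of variables [J], the description of chaos through Cameron–Martin shifts [Sh], and Remy's theorem [R]. Part II uses the direct and inverse theorems of [LW], which rest on Pontryagin space theory.

**Organization.**

| | Sections |
|---|---|
| Background | 2. The two basic objects; 3. Preliminaries from the literature |
| Part I: The Circle | 4. The atomic phase; 5. Identification of the intensity |
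| Part II: The Sine$_\beta$ System | 6. Construction of the spectral measure; 7. Direct and inverse theorems |

## 2. The two basic objects

We write $d\zeta$ for normalized arc length, $\mu(f)=\int f\,d\mu$, and $m^*\mu(A)=\mu(m(A))$. The letter $\mathbf e$ denotes a standard exponential variable. Measures on $\mathbb T$ carry the weak topology, and measures on $\mathbb R$ the vague topology.

### The measure $\mu_\beta$

We use standard facts from [Si]. The monic orthogonal polynomials and their reversals satisfy
$$\Phi_{k+1}=z\Phi_k-\bar\alpha_k\Phi_k^*,\qquad \Phi^*_{k+1}=\Phi_k^*-\alpha_kz\Phi_k,\qquad E_k:=\|\Phi_k\|^2=\prod_{j<k}(1-|\alpha_j|^2). \tag{2.1}$$
Put $B_k=z\Phi_k/\Phi_k^*$ and $\gamma_k=\alpha_kB_k(1)$. The factor $B_k(1)$ is unimodular and depends only on earlier coefficients. Hence $(\gamma_k)$ has the same law as $(\alpha_k)$.

Let $\tau$ be uniform on $\mathbb T$ and independent of everything else. The polynomial
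$$P_n=z\Phi_{n-1}-\bar\tau\Phi_{n-1}^*$$
has simple zeros $z_1,\dots,z_n\in\mathbb T$, which we label in random order. The quadrature measure
$$\mu^{(n)}=\sum_i\omega_i\delta_{z_i},\qquad \omega_i^{-1}=\sum_{k<n}|\Phi_k(z_i)|^2/E_k, \tag{2.2}$$
has Verblunsky coefficients $\alpha_0,\dots,\alpha_{n-2},\tau$. It has the same moments of order less than $n$ as $\mu_\beta$, so $\mu^{(n)}\to\mu_\beta$.

Let $\mathcal X$ be the space of real harmonic functions on $\mathbb D$ that vanish at $0$, with locally uniform convergence. Set
$$\ell_\zeta(z)=-\log|1-\bar\zeta z|,\qquad Y_n=\beta\sum_i\ell_{z_i}=-\beta\log\big|\Phi_{n-1}^*(1-\tau B_{n-1})\big|\in\mathcal X.$$

**2.1 Lemma.** *The following statements hold.*

(i) *Almost surely $n^pE_n\to M$, where $M$ has the law of $\mathbf e^{\,p}$.*

(ii) *Almost surely $\Phi_n^*$ converges locally uniformly on $\mathbb D$ to a zero-free function $\Phi_\infty^*$. Moreover, $Y_n\to Y:=-\beta\log|\Phi_\infty^*|$ in probability.*

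(iii) *We have $\log|P_n(1)|/\log n\to0$ in probability.*

*Proof.* (i) By (1.1), $-a\log E_n=\sum_{k=1}^n\mathbf e_k/k$ with independent standard exponentials $\mathbf e_k$. The variances are summable, so this sum minus $\log n$ converges almost surely. The sum has the law of the maximum of $n$ independent standard exponentials. Hence $\mathbb P(M^a>x)=\lim(1-x/n)^n=e^{-x}$.

(ii) Fix $r<1$ and put $\rho_k=\max_{|z|\le r}|B_k(z)|\le r$. From
$$B_{k+1}=z\,\frac{B_k-\bar\alpha_k}{1-\alpha_kB_k}$$
we get $\rho_{k+1}\le r(\rho_k+|\alpha_k|)$, and therefore $\mathbb E\rho_k^2=O(1/k)$. Now $\log\Phi_n^*=\sum_{k<n}\log(1-\alpha_kB_k)$ is a martingale in the Hardy space $H^2(r\mathbb D)$. Its increments have second moments $O(k^{-2})$, so it converges. The claim about $Y_n$ follows because $\rho_n\to0$ in probability.

(iii) We have $|P_n(1)|=|1-\tau B_{n-1}(1)|\prod_{k<n-1}|1-\gamma_k|$. The logarithms of the factors are independent and centred, and their variances sum to $O(\log n)$. ∎

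### The Sine$_\beta$ Hamiltonian

Let $W_1,W_2$ be independent two-sided Brownian motions that vanish at $0$. With $s=2p\log t$, put
$$w(t)=\xi(t)+i\eta(t),\qquad \eta(t)=e^{W_2(s)-s/2},\qquad \xi(t)=\int_0^se^{W_2(u)-u/2}\,dW_1(u).$$
The *Sine$_\beta$ Hamiltonian* is $H(t)=H_{w(t)}$, $t>0$. Note that $w(1)=i$ and $\det H=1/4$. Since $\operatorname{tr}H\ge1$, the limit point case holds at infinity.

## 3. Preliminaries from the literature

**3.1. Canonical systems with two singular endpoints.** Let $H=(h_{ij})$ be a real, positive definite, locally integrable $2\times2$ matrix function on $(0,\infty)$ that is not integrable at infinity. It belongs to the class $\mathbb H$ of [LW, Definition 2.2] if it is not integrable at $0$ and satisfies the following conditions.

- **(I)** $\int_0^1h_{22}<\infty$.
- **(HS)** $\int_0^1h_{11}(t)\int_0^th_{22}(s)\,ds\,dt<\infty$.
- **(Δ)** Put $X_0=(1,0)^T$ and $X_k(t)=\int_1^tJHX_{k-1}$. For some $N$, a non-zero element of $\operatorname{span}\{X_0,\dots,X_N\}$ lies in $L^2(H|_{(0,1)})$.

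The least such $N$ is denoted by $\Delta(H)$. For $H\in\mathbb H$ the following holds [LW, §3.1 and Theorems 4.2, 4.5, 4.8, 5.1, 6.2].

(a) The equation $y'=zJHy$ has a unique solution $\varphi(t,z)$ that tends to $(0,1)^T$ as $t\to0$. There is a second solution $\theta$ with $\theta_1\varphi_2-\theta_2\varphi_1=1$. Both are real entire functions of $z$.

(b) The condition $\theta-q_H\varphi\in L^2(H|_{(1,\infty)})$ defines a function $q_H$ on $\mathbb C\setminus\mathbb R$. It is the product of a real polynomial and a Nevanlinna function.

(c) Stieltjes inversion of $q_H$ gives a positive measure $\mu_H$ with $\int(1+\lambda^2)^{-\Delta(H)-1}d\mu_H<\infty$. The map $f\mapsto\int\varphi^THf\,dt$ extends to a unitary map from $L^2(H)$ onto $L^2(\mu_H)$. In particular, $\mu_H\ne0$.

(d) If $\tilde H\in\mathbb H$ and $\mu_{\tilde H}=\mu_H$, then $\tilde H$ is a reparameterization of $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)H\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$ for some $b\in\mathbb R$.

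For Hamiltonians that are integrable at $0$, the same statements hold with $\Delta=0$ by the theory of Weyl and de Branges [dB].

**3.2. Circular β-ensembles.** The ensemble C$\beta$E$_n$ has the density
$$Z_n^{-1}\prod_{i<j}|z_i-z_j|^\beta,\qquad Z_n=\frac{\Gamma(1+an)}{\Gamma(1+a)^n}.$$

(a) The measure with Verblunsky coefficients $\alpha_{n-2},\dots,\alpha_0,\tau$, in this reversed order, has C$\beta$E$_n$ nodes. Its weights are Dirichlet$(a,\dots,a)$ and independent of the nodes [KN].

(b) Under C$\beta$E$_n$, the power sums $s_k=\sum_iz_i^k$, $k\ge1$, converge jointly in law to independent rotation invariant complex Gaussians with second absolute moments $2k/\beta$ [JM].

**3.3. Multiplicative chaos.** Let $0<\sigma<2$. A *field with parameter $\sigma$* is a centred Gaussian element $X$ of $\mathcal X$ with $\mathbb EX(z)X(z')=\sigma\ell_{z'}(z)$. Its chaos is
$$\mathfrak m_X=\lim_{r\to1}(1-r^2)^{\sigma/2}e^{X(r\zeta)}\,d\zeta ,$$
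where the integral of each continuous function converges in $L^1$ [Ka, Sh]. We take the limit along a fixed sequence of radii for which it exists almost surely. Then $\mathfrak m_{X+\chi}=e^\chi\mathfrak m_X$ for every harmonic polynomial $\chi\in\mathcal X$.

By the Cameron–Martin formula, for bounded continuous $f$ and $\Psi$,
$$\mathbb E[\mathfrak m_X(f)\Psi(X)]=\int_{\mathbb T}f(\zeta)\,\mathbb E\Psi(X+\sigma\ell_\zeta)\,d\zeta. \tag{3.1}$$
This identity determines $\mathfrak m_X$ among $X$-measurable random measures. We use two further results.

(a) The total mass $\mathfrak m_X(\mathbb T)$ has the law of $\mathbf e^{-\sigma/2}/\Gamma(1-\sigma/2)$. This is the Fyodorov–Bouchaud formula, proved in [R].

(b) For $\beta>2$, the measure $\mu_\beta$ has the law of $\mathfrak m_X/\mathfrak m_X(\mathbb T)$ with $\sigma=4/\beta$ [CN].

# PART I: The Circle

In this part $0<\beta<2$, so that $a<1<p$.

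## 4. The atomic phase

**4.1 Theorem (The measure $\mu_\beta$ for $\beta<2$).** *Let $M$ and $Y$ be as in Lemma 2.1, and put $\nu=\mu_\beta/M$. Then $Y$ is a field with parameter $\beta$, and for every continuous $f\ge0$,*
$$\mathbb E\big[e^{-\nu(f)}\,\big|\,Y\big]=\exp\big(-\Gamma(1-a)\,\mathfrak m_Y(f^a)\big). \tag{4.1}$$
*Equivalently, $\nu=\sum_jx_j\delta_{\zeta_j}$, where, given $Y$, the points $(\zeta_j,x_j)$ form a Poisson process on $\mathbb T\times(0,\infty)$ with intensity*
$$\mathfrak m_Y(d\zeta)\;a\,x^{-1-a}\,dx .$$

This Poisson construction is the dual chaos of [DS, BJRV].

**4.2 Corollary (Duality between $\beta$ and $4/\beta$).** *Sample $\mu_{4/\beta}$, and then sample independent points $\zeta_1,\zeta_2,\dots$ from it. Let $(\pi_j)$ be an independent sequence with the Poisson–Dirichlet law $\mathrm{PD}(\beta/2,0)$. Then $\sum_j\pi_j\delta_{\zeta_j}$ has the law of $\mu_\beta$.*

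*Proof.* Condition on $Y$. The $x_j$ are then the jumps of an $a$-stable subordinator on a finite interval. Ranked and normalized, they have the law $\mathrm{PD}(a,0)$, whatever the length of the interval [PY]. Their positions are independent marks with law $\mathfrak m_Y/\mathfrak m_Y(\mathbb T)$. Now apply 3.3(b) with $4/\beta$ in place of $\beta$. ∎

**4.3 Remark.** The frozen chaos with $\sigma=4/\beta$ has stable index $\sqrt{\beta/2}$ [MRV]. Since this differs from $\beta/2$, its normalization is not $\mu_\beta$.

The proof of Theorem 4.1 occupies the rest of Part I. We first move the base point from one end of the finite model to the other. The reversal of the coefficients goes back to [KN].

**4.4 Lemma.** *The nodes in (2.2) form a C$\beta$E$_n$, and*
$$\omega_i=\frac{E_{n-1}}{D_i\,|P_n'(z_i)|^2},$$
*where $(D_i)$ is Dirichlet$(a,\dots,a)$ and independent of the nodes.*

*Proof.* Fix a node $z=z_i$ and put
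$$v_k=E_k^{-1/2}\binom{\Phi_k(z)}{\Phi_k^*(z)},\qquad T(\alpha)=\frac1{\sqrt{1-|\alpha|^2}}\begin{pmatrix}1&-\bar\alpha\\-\alpha&1\end{pmatrix},\qquad S=\begin{pmatrix}z&0\\0&1\end{pmatrix},\qquad R=\begin{pmatrix}0&1\\\tau&0\end{pmatrix}.$$
Then $v_{k+1}=T(\alpha_k)Sv_k$. Moreover,
$$RT(\alpha)^{-1}R^{-1}=T(-\tau\bar\alpha),\qquad RS^{-1}R^{-1}=z^{-1}S.$$
Hence the vectors $z^kRSv_{n-1-k}$ satisfy the same recursion with the coefficients $\alpha_k'=-\tau\bar\alpha_{n-2-k}$. Since $P_n(z)=0$, the initial vector $RSv_{n-1}$ is a multiple of $(1,1)^T$. The final vector is a multiple of $(1,\tau z)^T$.

It follows that $z_i$ is a node of the measure with coefficients $\alpha_0',\dots,\alpha_{n-2}',\tau$. By (2.2), its weight there is
$$D_i=\omega_i|\Phi_{n-1}(z_i)|^2/E_{n-1}.$$
By rotation invariance, 3.2(a) applies to that measure.

Finally, $P_n(z)/(z-z_i)$ is monic of degree $n-1$. Its inner product with $\Phi_{n-1}$ in $L^2(\mu^{(n)})$ gives
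$$E_{n-1}=\omega_iP_n'(z_i)\overline{\Phi_{n-1}(z_i)}.$$
Eliminating $|\Phi_{n-1}(z_i)|$ proves the formula. ∎

Since $Y_n(z)=\beta\operatorname{Re}\sum_k\bar s_kz^k/k$, it follows from 3.2(b) that $Y$ is a field with parameter $\beta$. Define
$$b_i=\frac{a\,n^{1-p}}{|P_n'(z_i)|^2},\qquad \mathfrak m_n=\frac1{\Gamma(1+a)}\sum_ib_i^a\,\delta_{z_i}.$$

**4.5 Lemma.** *There are constants $c_n\to1$ such that, for measurable $F\ge0$,*
$$\mathbb E\sum_i\mathfrak m_n(\{z_i\})\,F\big(z_i,\{z_j\}_{j\ne i}\big)=c_n\int_{\mathbb T}\mathbb E\,F(\zeta,\mathrm{C}\beta\mathrm{E}_{n-1})\,d\zeta. \tag{4.2}$$
*Moreover, $\max_ib_i\to0$ in probability.*

*Proof.* The factor $|P_n'(z_i)|^{-\beta}$ cancels all terms of the density that contain $z_i$. This gives (4.2) with
$$c_n=\frac{(an)^a}{\Gamma(1+a)}\frac{Z_{n-1}}{Z_n}=(an)^a\,\frac{\Gamma(1+an-a)}{\Gamma(1+an)}\longrightarrow1.$$
By (4.2) and rotation invariance,
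$$\mathbb P(\max_i b_i>\delta)\le\delta^{-a}\,\mathbb E\sum_ib_i^a\mathbf 1_{b_i>\delta}=\delta^{-a}\Gamma(1+a)\,c_n\,\mathbb P\big(|P_{n-1}(1)|^2<an^{1-p}/\delta\big).$$
Since $p>1$, this tends to zero by Lemma 2.1(iii). ∎

In particular, $\mathbb E\,\mathfrak m_n(\mathbb T)=c_n$, so the pairs $(\mathfrak m_n,Y_n)$ are tight.

**4.6 Lemma.** *Let $(\mathfrak m_*,Y_*)$ be a limit in law of a subsequence of $(\mathfrak m_n,Y_n)$. For continuous $f\ge0$ and bounded continuous $\Psi$,*
$$\mathbb E\big[e^{-\nu(f)}\Psi(Y)\big]=\mathbb E\big[e^{-\Gamma(1-a)\mathfrak m_*(f^a)}\Psi(Y_*)\big]. \tag{4.3}$$

*Proof.* Let $G_n$ be an independent Gamma variable of shape $an$. The variables $g_i=G_nD_i$ are independent Gamma variables of shape $a$, and they are independent of the nodes. By Lemmas 4.4 and 2.1(i),
$$\nu_n:=\sum_i\frac{b_i}{g_i}\delta_{z_i}=\frac{an}{G_n}\cdot\frac{\mu^{(n)}}{n^pE_{n-1}}\longrightarrow\nu\quad\text{in probability}.$$
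As $s\searrow0$, the substitution $u=s/g_1$ and monotone convergence give
$$1-\mathbb Ee^{-s/g_1}=\frac{s^a}{\Gamma(a)}\int_0^\infty(1-e^{-u})e^{-s/u}\frac{du}{u^{1+a}}\sim\frac{\Gamma(1-a)}{\Gamma(1+a)}\,s^a .$$
Since $\max_ib_i\to0$ and $\mathfrak m_n(\mathbb T)$ is tight, we obtain
$$\mathbb E\big[e^{-\nu_n(f)}\,\big|\,z_1,\dots,z_n\big]-e^{-\Gamma(1-a)\mathfrak m_n(f^a)}\longrightarrow0$$
in probability. Multiply by $\Psi(Y_n)$, take expectations and pass to the limit. ∎

## 5. Identification of the intensity

Fix $(\mathfrak m_*,Y_*)$ as in Lemma 4.6. We show that $\mathfrak m_*=\mathfrak m_{Y_*}$, beginning with the total mass.

**5.1 Lemma.** *Almost surely $\mathfrak m_*(\mathbb T)=\mathfrak m_{Y_*}(\mathbb T)$.*

*Proof.* Write $Q=\mathfrak m_*(\mathbb T)$ and $Q'=\mathfrak m_{Y_*}(\mathbb T)$. Take $f=s$ constant and $\Psi=1$ in (4.3). With an independent copy $\mathbf e'$ of $\mathbf e$, Lemma 2.1(i) gives
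$$\mathbb Ee^{-\Gamma(1-a)s^aQ}=\mathbb Ee^{-s\mathbf e^{-p}}=\mathbb P(\mathbf e'\mathbf e^{\,p}>s)=\mathbb Ee^{-s^a(\mathbf e')^{-a}}.$$
Thus $Q$ has the law of $\mathbf e^{-a}/\Gamma(1-a)$. By 3.3(a), so does $Q'$. In particular, both are positive and have mean one.

Let $\Psi\ge0$ be bounded and continuous. By Fatou's lemma, (4.2) and (3.1),
$$\mathbb E[Q\Psi(Y_*)]\le\lim_nc_n\int_{\mathbb T}\mathbb E\Psi(Y_{n-1}+\beta\ell_\zeta)\,d\zeta=\mathbb E[Q'\Psi(Y_*)].$$
Hence $\mathbb E[Q\,|\,Y_*]\le Q'$. Equality holds because the means agree. Consequently,
$$\mathbb E\frac{(\sqrt Q-\sqrt{Q'})^2}{\sqrt{Q'}}=2\,\mathbb E\sqrt{Q'}-2\,\mathbb E\sqrt Q=0.\qquad∎$$

To pass from the total mass to the measure, we move the nodes by distances of order $1/n$, as in [J].

**5.2 Lemma.** *Let $\chi\in\mathcal X$ be a harmonic polynomial. The law of $(e^\chi\mathfrak m_*,Y_*+\chi)$ is absolutely continuous with respect to the law of $(\mathfrak m_*,Y_*)$.*

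*Proof.* Write $\chi(z)=\operatorname{Re}\sum_{k\ge1}\chi_kz^k$ and put $\psi(x)=p\operatorname{Re}\sum_k i\chi_ke^{ikx}$. Replace each node $z_j=e^{ix_j}$ by
$$\tilde z_j=e^{i(x_j+\psi(x_j)/n)}.$$
For large $n$ this is a diffeomorphism of the circle. Objects built from the new nodes carry a tilde.

*Step 1: expansion.* The addition formula for the sine gives, uniformly in the nodes,
$$\log\frac{|\tilde z_i-\tilde z_j|}{|z_i-z_j|}=\frac{K(x_i,x_j)}n+\frac{K_2(x_i,x_j)}{n^2}+O(n^{-3}), \tag{5.1}$$
where
$$K(x,x')=\frac{\psi(x)-\psi(x')}2\cot\frac{x-x'}2,\qquad K_2(x,x')=-\frac{K(x,x')^2}2-\frac{(\psi(x)-\psi(x'))^2}8 .$$
Both are symmetric trigonometric polynomials. Let $d$ bound their degrees and that of $\psi$.

We have $K(x,x)=\psi'(x)$. Testing on single Fourier modes also gives
$$\int_0^{2\pi}K(x,x')\frac{dx'}{2\pi}=-\frac{\chi(e^{ix})}\beta,\qquad \beta\int_0^{2\pi}\psi(x)\,\partial_x\ell_{e^{ix}}(z)\frac{dx}{2\pi}=\chi(z). \tag{5.2}$$

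*Step 2: the field and the measure.* The empirical measure of the nodes tends to $d\zeta$ in probability. By the second formula in (5.2), $\tilde Y_n-Y_n\to\chi$ in probability.

Suppose that $s_1,\dots,s_d$ lie in a fixed bounded set. Then the sum over the nodes of a trigonometric polynomial of degree at most $d$ is $n$ times its mean, plus $O(1)$. Summing (5.1) over $j\ne i$ therefore gives
$$\tilde b_i^{\,a}=b_i^a\exp\big(\chi(z_i)+O(1/n)\big),$$
uniformly in $i$.

*Step 3: the density.* A change of variables yields $\mathbb EF(\mathfrak m_n,Y_n)=\mathbb E[F(\tilde{\mathfrak m}_n,\tilde Y_n)R_n]$, where
$$R_n=\prod_i\Big(1+\frac{\psi'(x_i)}n\Big)\prod_{i<j}\frac{|\tilde z_i-\tilde z_j|^\beta}{|z_i-z_j|^\beta}.$$
If $s_1,\dots,s_d$ are bounded, then
$$\sum_{i,j}K(x_i,x_j)=-\frac{2n}\beta\sum_i\chi(z_i)+O(1),$$
and $n^{-2}\sum_{i\ne j}K_2(x_i,x_j)$ is a constant plus $O(1/n)$. Hence, with a constant $c_\chi$,
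$$\log R_n=c_\chi-\operatorname{Re}\sum_k\chi_ks_k+O(1/n).$$
Each $s_k$ is a continuous function of $Y_n$. So $R_n=R(Y_n)(1+O(1/n))$ for a fixed continuous function $R>0$ on $\mathcal X$.

*Step 4: the limit.* Let $F$ be bounded and continuous, and let it vanish unless $s_1,\dots,s_d$ lie in a bounded set. Since $\tilde s_k-s_k=O(1)$ for all configurations, the estimates above apply wherever $F(\tilde{\mathfrak m}_n,\tilde Y_n)\ne0$. In particular, $R_n$ is bounded there. We obtain
$$\mathbb EF(\mathfrak m_*,Y_*)=\mathbb E\big[F(e^\chi\mathfrak m_*,Y_*+\chi)R(Y_*)\big].$$
This identity extends to all Borel functions $F\ge0$. Since $R>0$, the assertion follows. ∎

*Proof of Theorem 4.1.* By Lemma 5.2, the almost sure identity of Lemma 5.1 also holds for the shifted pair. Thus, almost surely,
$$\mathfrak m_*(e^\chi)=\mathfrak m_{Y_*+\chi}(\mathbb T)=\mathfrak m_{Y_*}(e^\chi).$$
The functions $e^\chi$, where $\chi$ has coefficients in $\mathbb Q+i\mathbb Q$, span a dense subspace of $C(\mathbb T)$. Hence $\mathfrak m_*=\mathfrak m_{Y_*}$. Since $Y_*$ has the law of $Y$, formula (4.3) becomes (4.1).

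The right-hand side of (4.1) is the Laplace functional of the stated Poisson sum, because $\int_0^\infty(1-e^{-sx})\,ax^{-1-a}dx=\Gamma(1-a)s^a$. ∎

# PART II: The Sine$_\beta$ System

From now on $\beta>0$ is arbitrary.

## 6. Construction of the spectral measure

Let $\mu_\beta^{\rm per}$ be the $2\pi$-periodic lift of $\mu_\beta$ to $\mathbb R$, and let $d_c(\lambda)=c\lambda$.

**6.1 Theorem (The spectral measure).** *Let $H$ be the Sine$_\beta$ Hamiltonian.*

(i) *If $\beta>2$, then $H$ is almost surely integrable at $0$. If $\beta\le2$, then almost surely $H\in\mathbb H$ and $\Delta(H)\le\lfloor\frac12+\frac1\beta\rfloor$.*

(ii) *There are positive random variables $\kappa_n$ such that $\kappa_n\,d_{1/n}^*\mu_\beta^{\rm per}\to\mu_H$ in law.*

We need two deterministic lemmas and two lemmas about the discrete model. Put $N=\lfloor(p+1)/2\rfloor$. Fix $\varepsilon\in(0,\frac12)$ so small that $e:=1-\varepsilon$ satisfies $(2N+1)e>p$. The singularity at $0$ will be controlled by the bounds
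$$h_{11}(t)\le Ct^{-p-\varepsilon},\qquad h_{22}(t)\le Ct^{p-\varepsilon},\qquad t\le1. \tag{6.1}$$
By positivity they imply $|h_{12}(t)|\le Ct^{-\varepsilon}$. In the next two lemmas all Hamiltonians have determinant $1/4$, and $e$ has the meaning just given.

**6.2 Lemma.** *Let $H$ satisfy (6.1). If $p<1$, then $H$ is integrable at $0$. If $p\ge1$ and $H$ is not integrable at $0$, then $H\in\mathbb H$ and $\Delta(H)\le N$.*

*Proof.* For $p<1$ we have $N=0$ and so $p+\varepsilon<1$, which gives the first claim.

Let $p\ge1$. Conditions (I) and (HS) follow directly from (6.1). For (Δ), put $(u_0,v_0)=(1,0)$ and
$$u_k(t)=-\int_0^t(h_{12}u_{k-1}+h_{22}v_{k-1}),\qquad v_k(t)=\int_1^t(h_{11}u_{k-1}+h_{12}v_{k-1}).$$
Since $Ne<p$, induction gives $u_k=O(t^{ke})$ and $v_k=O(t^{ke-p})$ for $k\le N$.

Also by induction, $(u_k,v_k)^T$ lies in the span of $X_0,\dots,X_k$. It is non-zero because $H$ is invertible. Finally,
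$$h_{11}u_N^2+h_{22}v_N^2=O\big(t^{(2N+1)e-p-1}\big)$$
is integrable at $0$. ∎

**6.3 Lemma.** *Let $H_n$ be Hamiltonians on $(1/n,\infty)$ that converge to $H$ locally uniformly on $(0,\infty)$. Suppose that they satisfy (6.1) with a common constant. Let $\varphi^{(n)}$ be the solution for $H_n$ with value $(0,1)^T$ at $1/n$. Then $\varphi^{(n)}\to\varphi$ locally uniformly on $(0,\infty)\times\mathbb C$, and $\mu_{H_n}\to\mu_H$.*

*Proof.* The limit $H$ satisfies (6.1), so 3.1 applies by Lemma 6.2. Put $f_0=(0,1)^T$ and $f_k(t)=\int_0^tJHf_{k-1}$. For $t\le1$, the quantity
$$M_k(t)=\max\{t^{-p}|f_{k,1}(t)|,\ |f_{k,2}(t)|\}$$
satisfies $M_k(t)\le2C\int_0^ts^{-\varepsilon}M_{k-1}(s)\,ds$. Hence $M_k(t)\le(2Ct^e/e)^k/k!$.

The series $\sum_kz^kf_k$ is therefore a solution that tends to $(0,1)^T$ at $0$, and so it equals $\varphi$. The same bounds hold for $H_n$, extended by zero. Dominated convergence gives $\varphi^{(n)}\to\varphi$ for $t\le1$. Continuous dependence on the coefficients extends this to $t>1$.

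Let $m$ be the classical Weyl coefficient of $H|_{(1,\infty)}$. At $t=1$, the vector $\theta-q_H\varphi$ is a multiple of $(1,-m)^T$. The Wronskian shows that the multiple is $1/(\varphi_2+m\varphi_1)$. Thus, evaluating at $t=1$,
$$G:=\frac{m\varphi_2-\varphi_1}{\varphi_2+m\varphi_1}=q_H\,(\varphi_1^2+\varphi_2^2)-\varphi^T\theta .$$
Define $m_n$ and $G_n$ in the same way from $H_n$.

Each $G_n$ is a Nevanlinna function. Indeed, its Cayley transform $(1+iG_n)/(1-iG_n)$ is the product of those of the Nevanlinna functions $m_n$ and $-\varphi^{(n)}_1/\varphi^{(n)}_2$.

Since $H$ is in the limit point case at infinity, its Weyl discs shrink to a point, and $m_n\to m$. Hence $G_n\to G$ in the upper half-plane, and the representing measures converge vaguely. By 3.1(b) and Stieltjes inversion, this means
$$|\varphi^{(n)}(1,\lambda)|^2\,\mu_{H_n}(d\lambda)\longrightarrow|\varphi(1,\lambda)|^2\,\mu_H(d\lambda).$$
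The weights converge locally uniformly to a positive continuous function, so we can divide by them. ∎

Next we write the Szegő recursion as a canonical system, following Valkó and Virág [VV1]. Define real variables $U_k,V_k$ and points $w_k=\xi_k+i\eta_k$ by
$$U_k+i\exp V_k=i\,\frac{1+\gamma_k}{1-\gamma_k},\qquad w_0=i,\qquad \xi_{k+1}=\xi_k+\eta_kU_k,\qquad \eta_{k+1}=\eta_k\exp V_k.$$
Then $\eta_k=E_k/|\Phi_k^*(1)|^2$. For $n\ge2$ put
$$w^{(n)}(t)=\frac{w_k-\xi_{n-1}}{\eta_{n-1}}\quad\text{for } t\in I_k=\Big[\frac{k+1}n,\frac{k+2}n\Big),\ k\ge0,\qquad H_n(t)=H_{w^{(n)}(t)}.$$

**6.4 Lemma.** *We have $\mu_{H_n}=\kappa_n\,d_{1/n}^*\mu_\beta^{\rm per}$ with $\kappa_n=2n/\eta_{n-1}$.*

*Proof.* For a solution $y$ put $A[y]=y_2+w^{(n)}y_1$ and $A^\sharp[y]=y_2+\overline{w^{(n)}}y_1$. Inside $I_k$ the system reads
$$A'=-\tfrac{iz}2A,\qquad (A^\sharp)'=\tfrac{iz}2A^\sharp .$$
At the right end of $I_k$ these quantities jump to
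$$A+\delta_k(A-A^\sharp),\qquad A^\sharp+\bar\delta_k(A^\sharp-A),\qquad\text{where }\ \delta_k=\frac{w_{k+1}-w_k}{2i\eta_k}=\frac{\gamma_k}{1-\gamma_k}.$$
Put $Z=\exp(iz/n)$. Comparison with (2.1) shows by induction that, at the left end of $I_k$,
$$A[\varphi^{(n)}]=Z^{-k/2}\frac{\Phi_k^*(Z)}{\Phi_k^*(1)},\qquad A^\sharp[\varphi^{(n)}]=Z^{-k/2}\frac{\Phi_k(Z)}{\Phi_k(1)}. \tag{6.2}$$

Now keep the Hamiltonian constant from $I_k$ onwards. For $\operatorname{Im}z>0$, the square integrable solution is the one with $A=0$ on $I_k$. The Weyl coefficient of the modified system is therefore $A[\theta^{(n)}]/A[\varphi^{(n)}]$, where $\theta^{(n)}(1/n)=(1,0)^T$. It is analytic across $\mathbb R$, with imaginary part
$$\frac{\eta_k/\eta_{n-1}}{|A[\varphi^{(n)}]|^2}=\frac{E_k}{\eta_{n-1}\,|\Phi_k^*(\exp(i\lambda/n))|^2},\qquad\lambda\in\mathbb R.$$
As $k\to\infty$, these Weyl coefficients tend to $q_{H_n}$. By the Bernstein–Szegő approximation, $E_k|\Phi_k^*|^{-2}d\zeta\to\mu_\beta$. This proves the claim. ∎

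**6.5 Lemma.** *The processes $w^{(n)}$ converge in law to $w$, locally uniformly on $(0,\infty)$. The Hamiltonians $H_n$ satisfy (6.1) with a tight sequence of constants $C_n$.*

*Proof.* *Step 1: convergence.* The pairs $(U_k,V_k)$ are independent. Conjugating $\gamma_k$ changes the sign of $U_k$ and preserves $V_k$. By rotation invariance and (1.1), $\mathbb EV_k=-p/(k+1)$.

For $|\gamma_k|\le\frac12$ we have $U_k=-2\operatorname{Im}\gamma_k+O(|\gamma_k|^2)$ and $V_k=2\operatorname{Re}\gamma_k+O(|\gamma_k|^2)$. For $k\ge k_0$, with $k_0$ large, the event $|\gamma_k|>\frac12$ contributes exponentially little to the first four moments. So for $k\ge k_0$,
$$\mathbb EU_k=\mathbb EU_kV_k=0,\qquad \mathbb EU_k^2,\ \operatorname{Var}V_k=\frac{2p}k+O(k^{-3/2}),\qquad \mathbb E(U_k^4+V_k^4)=O(k^{-2}).$$
For $k<k_0$ the variables $V_k$ still have finite fourth moments.

Fix $t_0\in(0,1)$. By the functional central limit theorem, the sums of $(U_k,V_k)$ over $nt_0\le k\le nt$ converge to the increments of $(W_1(s),W_2(s)-s/2)$, where $s=2p\log t$. The sums of the $U_k$ are martingales with bounded variances, so the stochastic integrals converge jointly with them [KP, Theorem 2.2]. This gives convergence of the path normalized at $t_0$. Normalizing at $t=1$ instead is a continuous operation.

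*Step 2: the bound for the imaginary part.* Put $\delta=\varepsilon/5$. For $t\in I_k$ with $t\le1$,
$$\log\operatorname{Im}w^{(n)}(t)=-p\log t-S_k+O(1),\qquad S_k=\sum_{l=k}^{n-2}(V_l-\mathbb EV_l).$$
For $j\ge1$ let $\Lambda_j=\{k\ge0:\ n\exp(-j)\le k+1<n\}$. Doob's inequality with fourth moments gives
$$\mathbb P\Big(\max_{k\in\Lambda_j}|S_k|>L+\delta j\Big)\le\frac{cj^2}{(L+\delta j)^4}.$$
The sum over $j$ tends to zero as $L\to\infty$, uniformly in $n$. Hence
$$L_n^{-1}t^{-p+\delta}\le\operatorname{Im}w^{(n)}(t)\le L_nt^{-p-\delta},\qquad 1/n\le t\le1,$$
with tight constants $L_n$ that depend only on the $V_l$.

*Step 3: the bound for the real part.* For $t\in I_k$ with $t\le1$ we have $\operatorname{Re}w^{(n)}(t)=-T_k$, where $T_k=\sum_{l=k}^{n-2}\eta_lU_l/\eta_{n-1}$. Condition on all $V_l$ and $|U_l|$. The signs of the $U_l$ remain independent and symmetric. By Kolmogorov's inequality, the conditional probability that
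$$\max_{k\in\Lambda_j}|T_k|>L\exp\big((p+2\delta)j\big)\quad\text{for some }j$$
is at most
$$\frac{L_n^2}{L^2}\sum_{j\ge1}\exp(-2\delta j)\sum_{l\in\Lambda_j}U_l^2 .$$
The double sum is tight in $n$. Indeed, the terms with $l<k_0$ are bounded by a fixed finite random variable, and the remaining terms have bounded expectation.

Thus $|\operatorname{Re}w^{(n)}(t)|\le L_n't^{-p-2\delta}$ with tight $L_n'$. Inserting both bounds into (1.2) gives (6.1). ∎

*Proof of Theorem 6.1.* By Lemma 6.5 and Skorokhod's theorem, every subsequence has a further subsequence along which copies of $(w^{(n)},C_n)$ converge almost surely. In particular, $H$ almost surely satisfies (6.1).

For $p\ge1$ we have, almost surely,
$$\int_0^1h_{11}\ge\frac12\int_0^1\eta=\frac1{4p}\int_{-\infty}^0\exp\Big(W_2(s)-\frac{(p-1)s}{2p}\Big)ds=\infty.$$
For $p=1$ this uses the recurrence of Brownian motion. Now (i) follows from Lemma 6.2, and (ii) from Lemmas 6.3 and 6.4. ∎

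## 7. Direct and inverse theorems

Let $\mathcal C(\lambda)=(1+i\lambda)/(1-i\lambda)$, and define a measure on $\mathbb R$ by
$$\widehat\mu_\beta=(1+\lambda^2)^{1+p}\,\mathcal C^*\mu_\beta .$$
We call it the *chaos on the line*. The power is the one prescribed by the coordinate change rule of Lemma 7.2 below. The chaos is subcritical for $\beta>2$ and critical for $\beta=2$ by [CN], and it is atomic for $\beta<2$ by Theorem 4.1.

**7.1 Theorem (Direct Spectral Theorem).** *Let $H$ be the Sine$_\beta$ Hamiltonian. The measure $(1+\lambda^2)^{-1-p}\mu_H$ is almost surely finite, and its normalized image under $\mathcal C$ has the law of $\mu_\beta$. In other words, $\mu_H$ and $\widehat\mu_\beta$ have the same law modulo positive constant factors.*

We write $\simeq$ for equality in law modulo such factors, which may be random.

**7.2 Lemma.** *For every conformal automorphism $m$ of $\mathbb D$, we have $|m'|^{-1-p}\,m^*\mu_\beta\simeq\mu_\beta$.*

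*Proof.* Let $X$ be a field with parameter $\sigma<2$. Put $o=m(0)$ and $X^m=X\circ m-X(o)$. The identity
$$\ell_{m(\zeta)}(m(z))=\ell_\zeta(z)-\tfrac12\log|m'(\zeta)m'(z)|$$
shows that $X^m$ has the law of $X$, and that $(\ell_{m(\zeta)}-\ell_o)^m=\ell_\zeta$. We have the well-known rule
$$\mathfrak m_{X^m}=\exp(-X(o))\,|m'|^{-1-\sigma/2}\,m^*\mathfrak m_X. \tag{7.1}$$
To verify it, test the right-hand side against $f$ and $\Psi(X^m)$. Apply (3.1), and then the Cameron–Martin formula for the factor $\exp(-X(o))$. The field $X$ is shifted by $\sigma(\ell_{m(\zeta)}-\ell_o)$, and the scalar factor that appears is
$$\exp\big(-\sigma\ell_{m(\zeta)}(o)+\tfrac\sigma2\ell_o(o)\big)=|m'(\zeta)|^{\sigma/2}.$$
Together with the Jacobian $|m'(\zeta)|$, it cancels the power in (7.1). So the right-hand side of (7.1) satisfies (3.1) for $X^m$. It is also a function of $X^m$, which proves (7.1).

For $\beta>2$ the lemma follows from 3.3(b), since $\sigma/2=p$.

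For $\beta<2$, formula (4.1) shows that multiplying $\nu$ by a function multiplies its intensity by the $a$-th power of that function. Here $\sigma/2=a$ and $a(1+p)=1+a$, so (7.1) gives the claim again.

Finally, $\mu_\beta\to\mu_2$ in law as $\beta\to2$, because each moment is a continuous function of finitely many Verblunsky coefficients. The identity between the normalized measures passes to this limit. ∎

*Proof of Theorem 7.1.* For $c>0$, the automorphism $m=\mathcal C\circ d_c\circ\mathcal C^{-1}$ satisfies
$$|m'(\mathcal C(\lambda))|=\frac{c(1+\lambda^2)}{1+c^2\lambda^2}.$$
Hence Lemma 7.2 gives $d_c^*\widehat\mu_\beta\simeq\widehat\mu_\beta$.

Put $\varrho_n=\kappa_nd_{1/(2n)}^*\widehat\mu_\beta$. This measure is obtained from $\kappa_nd_{1/n}^*\mu_\beta^{\rm per}$, restricted to $(-\pi n,\pi n)$, by two operations. One takes the image under $\lambda\mapsto2n\tan(\lambda/2n)$, and then multiplies by $(1+\lambda^2/4n^2)^{1+p}$. Both operations tend to the identity locally uniformly. By Theorem 6.1(ii),
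$$\varrho_n\to\mu_H\ \text{ in law},\qquad\text{while}\qquad\varrho_n\simeq\widehat\mu_\beta\ \text{ for every }n .$$

Let $f_R(\lambda)=(R-|\lambda|)_+$. Since $\alpha_k\to0$ almost surely, $\mu_\beta$ has full support [Si, §4.3]. So $\widehat\mu_\beta(f_1)>0$ almost surely. The portmanteau theorem gives
$$\mathbb P\big(\mu_H(f_1)<\delta\,\mu_H(f_R)\big)\le\mathbb P\big(\widehat\mu_\beta(f_1)<\delta\,\widehat\mu_\beta(f_R)\big).$$
Let $\delta\to0$ and then $R\to\infty$. Since $\mu_H\ne0$, we find that $\mu_H(f_1)>0$ almost surely.

Consequently $\varrho_n/\varrho_n(f_1)\to\mu_H/\mu_H(f_1)$ in law. Every term of this sequence has the law of $\widehat\mu_\beta/\widehat\mu_\beta(f_1)$, so $\mu_H\simeq\widehat\mu_\beta$. Finally, $\mu_\beta(\{-1\})=0$ almost surely by rotation invariance, so the passage through $\mathcal C$ loses no mass. ∎

**7.3 Theorem (Inverse Spectral Theorem).** *The following statements hold.*

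(i) *On a set of paths $w$ of probability one, the map $w\mapsto\{c\mu_H:c>0\}$ is injective. Thus the inverse spectral transform, normalized by $\det H=1/4$ and $w(1)=i$, takes the chaos on the line to the hyperbolic Brownian motion $w$.*

(ii) *Let $\varphi$ be the solution 3.1(a) of the system recovered in this way, and let $\tau$ be independent and uniform on $\mathbb T$. Then the zeros of*
$$z\mapsto(\varphi_2+i\varphi_1)(1,z)-\tau\,(\varphi_2-i\varphi_1)(1,z)$$
*form the Sine$_\beta$ process.*

*Proof.* (i) Consider two paths $w,\tilde w$ that satisfy (6.1) and the conclusion of Theorem 6.1(i). Suppose that $\mu_{H_{\tilde w}}=c\mu_{H_w}$.

The Hamiltonian $H_{cw}$ has the solutions $(\varphi_1/c,\varphi_2)^T$ and $(\theta_1,c\theta_2)^T$. The Weyl coefficient for this pair is $cq_{H_w}$. Any other choice of the second solution in 3.1(a) changes it by a real entire function, which does not affect Stieltjes inversion. So $\mu_{H_{cw}}=c\mu_{H_w}=\mu_{H_{\tilde w}}$.

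The transformation in 3.1(d) takes $H_{cw}$ to $H_{cw+b}$. Hence $H_{\tilde w}$ is a reparameterization of $H_{cw+b}$ for some real $b$. Both have determinant $1/4$ on $(0,\infty)$, so the reparameterization is the identity and $\tilde w=cw+b$. Evaluating at $t=1$ gives $c=1$ and $b=0$.

The inverse map is measurable by the Lusin–Souslin theorem. The second sentence of (i) now follows from Theorem 7.1.

(ii) Given (i), this is the description of Sine$_\beta$ in [VV2]. It also follows from our approximation. By (6.2), the corresponding function for $H_n$ at $t=1+1/n$ vanishes exactly when
$$\tau B_{n-1}(\exp(iz/n))=B_{n-1}(1).$$
Its zeros are thus the angles of a C$\beta$E$_n$, extended periodically and multiplied by $n$. These converge to Sine$_\beta$ [KS, VV1]. The limit function has the value $1-\tau\ne0$ at $z=0$, so Lemma 6.3 and Hurwitz's theorem identify the limit with its zero set. ∎
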